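# The squashed entanglement of Gaussian states and channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove De Palma's conjecture that Gaussian extensions suffice to compute the squashed entanglement of every bosonic Gaussian state. We then find, in closed form, the squashed entanglement of all thermal attenuators, thermal amplifiers and additive-noise channels. For additive noise of variance $\xi<1$ it equals $-\log\sin(\pi\xi/2)$. The proofs follow an idea of Lewin and Sabin: use Löwner's integral representation to reduce a quantum entropy inequality to log-determinants and Schur complements.

## 1. Introduction

The squashed entanglement [1, 2] of a state with $S(A)<\infty$ is
$$E_{\rm sq}(\rho_{AB})=\tfrac12\inf I(A:B|E),\qquad I(A:B|E)=I(A:BE)-I(A:E),$$
where the infimum runs over all extensions $\rho_{ABE}$. For a bosonic channel $\mathcal N$, the quantity $E_{\rm sq}(\mathcal N)$ is the supremum of $E_{\rm sq}((\mathrm{id}\otimes\mathcal N)\psi)$ over pure states $\psi$ with finite input energy. It bounds the two-way quantum and secret-key capacities [3]. Every extension gives an upper bound. Lower bounds are hard because $E$ is arbitrary.

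Logarithms are natural, and $g(x)=(x+1)\log(x+1)-x\log x$. The quadratures of $n$ modes satisfy $[R_j,R_k]=2\Theta_{jk}$, where $\Theta=i\Omega$ and $\Omega=\bigoplus\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Covariance matrices satisfy $V\pm\Theta\ge0$, and the vacuum has $V=1$. The centered Gaussian state with covariance $V$ is $\gamma_V$. The one-mode Gaussian channel $\mathcal N_{\tau,y}$ acts by $V\mapsto\tau V+y1$, where $\tau>0$ and $y\ge|1-\tau|$. It is quantum limited if $y=|1-\tau|$ and entanglement breaking if $y\ge1+\tau$.

### Previous results

- Takeoka, Guha and Wilde [3], Goodenough, Elkouss and Wehner [4], and Davis, Shirokov and Wilde [5] obtained upper bounds from particular Gaussian extensions. The bound in [4] stays positive on entanglement-breaking channels, and its authors ask for better extensions.
- De Palma [6] proved that $E_{\rm sq}(\mathcal N_{\tau,y})=\log\frac{1+\tau}{|1-\tau|}$ for quantum-limited channels and left the noisy case open. He conjectured [6, §V] that Gaussian extensions are optimal for every Gaussian state. For the states of Theorem 3 below, he proved the lower bound $\log(2\kappa-1)$ and an upper bound, which he conjectured to be exact.
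- Falco and De Palma [7] proved lower bounds for extreme multimode channels. They conjectured that Gaussian squashing is optimal for every Gaussian channel [7, Conjecture V.9].
- Gaussian optimality was recently proved for the entanglement of formation and the entanglement cost, by Adesso [8] and by Gao and Adesso [9]. These quantities bound $E_{\rm sq}$ from above.

### New results

Let $\mathcal L(V)$ be the set of matrix functions
$$M(t)=V+t\Theta-\int_{[-1,1]}\frac{d\mu(s)}{1+st},\qquad -1<t<1,\tag{1}$$
that satisfy $M(t)\ge0$ for all $t$. Here $\mu$ is a finite positive semidefinite matrix measure with $d\mu(-s)=\overline{d\mu(s)}$. Multiplied by $t$, the integral is Löwner's representation of an operator monotone function, with a matrix-valued measure.

For a positive matrix $M$ with diagonal blocks $M_A$ and $M_B$, put
$$\Phi(M)=\log\det M_A+\log\det M_B-\log\det M .$$

**Theorem 1.** *Let $\rho_{AB}$ be a finite-energy state of finitely many modes, with covariance $V$. Then*
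$$E_{\rm sq}(\rho)\ \ge\ \min_{M\in\mathcal L(V)}\ \frac18\int_{-1}^1\Phi(M(t))\,dt .$$
*If $\rho$ is Gaussian, equality holds, and the infimum defining $E_{\rm sq}(\rho)$ can be restricted to Gaussian extensions with finitely many modes.*

This proves De Palma's conjecture as an equality of infima. The infimum need not be attained with finitely many modes; see the remark in Section 4.

**Theorem 2.** *Let $|1-\tau|<y<1+\tau$ and $r=\frac{1-\tau}{1+\tau}$. Let $\varphi\in(0,\pi/2)$ be the unique solution of*
$$\varphi+r\arctan(r\cot\varphi)=\frac{\pi y}{2(1+\tau)}.\tag{2}$$
*Then*
$$E_{\rm sq}(\mathcal N_{\tau,y})=-\tfrac12\log\big(\sin^2\varphi+r^2\cos^2\varphi\big).\tag{3}$$
*In particular, $E_{\rm sq}(\mathcal N_{1,2\xi})=-\log\sin(\pi\xi/2)$ for $0<\xi<1$.*

At the two ends of the range of $y$, (3) tends to De Palma's value and to $0$. The table compares (3) with earlier upper bounds. The "pure resource" is the entanglement of the weakest two-mode squeezed vacuum that simulates the channel by teleportation [10].

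| $(\tau,y)$ | Bound of [4] | Pure resource | Exact value |
|---|---|---|---|
| $(1,1)$ | 0.744 | 0.392 | 0.347 |
| $(1/2,1)$ | 0.527 | 0.203 | 0.165 |

We do not claim a new best bound on two-way capacities: in both examples the relative-entropy bound of [11] is smaller.

**Theorem 3.** *Apply a two-mode squeezer of gain $\kappa\ge1$ to a thermal state of mean photon number $\bar n$ and a vacuum. The resulting state has*
$$E_{\rm sq}=g\big((\kappa-\tfrac12)\bar n+\kappa-1\big)-g(\bar n/2).$$

This is the value conjectured in [6]. Sending half of a two-mode squeezed vacuum with $n_0$ mean photons per mode through the pure-loss channel gives such a state, with $\bar n=(1-\tau)n_0$ and $\kappa=(n_0+1)/(\bar n+1)$. Hence the energy-constrained upper bound $g(\frac{1+\tau}2n_0)-g(\frac{1-\tau}2n_0)$ of [3] is the exact squashed entanglement at every energy.

**Corollary 4.** *For every multimode Gaussian channel, with or without a mean energy constraint, $E_{\rm sq}$ is unchanged if both the inputs and the extensions are restricted to be Gaussian.*

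### Method

Lewin and Sabin [12], building on [13], write an entropy with operator monotone derivative as an integral of log-determinants. They then prove monotonicity under compression one parameter at a time, using Schur complements. For a Gaussian extension, this decomposition produces a function of the form (1).

Our main observation is that a non-Gaussian extension also produces such a function, through a compression in the space of all observables. We use it to choose Gaussian states that can be mixed into the extension at arbitrarily small cost in $I(A:B|E)$.

We also borrow from other work. Differentiating entropy along Gaussian noise comes from [14, 15]. The resolvent decomposition of quantum Fisher information comes from [16, 17], and was applied to quantum convolution in [18]. Matrix geometric means were used for Gaussian entanglement in [19, 9].

## 2. Gaussian extensions

If $V$ has symplectic eigenvalues $\nu_j$, then $\det(V+t\Theta)=\prod_j(\nu_j^2-t^2)$ and $S(\gamma_V)=\sum_jg(\frac{\nu_j-1}2)$. Integration gives
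$$S(\gamma_V)=\frac14\int_{-1}^1\log\det(V+t\Theta)\,dt+n(1-\log2).\tag{4}$$

From now on, Gaussian extensions are centered and have finitely many modes. An extension of $\gamma_V$ with covariance $\begin{pmatrix}V&C\\C^T&V_E\end{pmatrix}$ has the *Schur function*
$$N(t)=V+t\Theta-C(V_E+t\Theta_E)^{-1}C^T .$$
Define
$$F(M)=\frac14\int_{-1}^1\Phi(M(t))\,dt,\qquad L(M)=\int_{-1}^1\log\det M(t)\,dt .$$
By (4) and Schur's determinant formula, a Gaussian extension satisfies
$$I(A:B|E)=F(N).\tag{5}$$

Write $M_0\#_\lambda M_1=M_0^{1/2}(M_0^{-1/2}M_1M_0^{-1/2})^\lambda M_0^{1/2}$ and $\#=\#_{1/2}$. Ando's inequality [20, Ch. 4] states that $(M_0\#M_1)_A\le(M_0)_A\#(M_1)_A$. Also $\det(M_0\#M_1)=\sqrt{\det M_0\det M_1}$. These facts give midpoint convexity, and hence
$$\lambda\mapsto\Phi(M_0\#_\lambda M_1)\quad\text{is convex.}\tag{6}$$

**Lemma 5.**

(a) *$\mathcal L(V)$ is compact under pointwise convergence. There is $c_V>0$ such that $c_V(1-|t|)\le M(t)\le2V$ for all $M\in\mathcal L(V)$. The functionals $F$ and $L$ are continuous and bounded on $\mathcal L(V)$.*

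(b) *The Schur functions of Gaussian extensions of $\gamma_V$ form a dense subset of $\mathcal L(V)$.*

(c) *If $M_j\in\mathcal L(V_j)$ for $j=0,1$ and $\lambda\in[0,1]$ is dyadic, then $M_0\#_\lambda M_1\in\mathcal L((1-\lambda)V_0+\lambda V_1)$.*

*Proof.* (a) The condition $M(0)\ge0$ bounds the mass of $\mu$ by $V$, which gives compactness. Clearly $M(t)\le V+t\Theta\le2V$. Since $M$ is concave and nonnegative, $M(t)\ge(1-|t|)M(0)$.

Suppose $M(0)z=0$. The nonnegative concave function $z^*M(t)z$ then vanishes identically, so $M(t)z=0$ for all $t$. Continue analytically and let $t\to i\infty$. Since $M(t)/t\to\Theta$, we get $z=0$. Compactness now gives $c_V$, and dominated convergence gives continuity.

(b) The Hermitian matrix $V_E^{-1/2}\Theta_EV_E^{-1/2}$ is a purely imaginary contraction. Diagonalizing it shows that Schur functions belong to $\mathcal L(V)$.

Conversely, let $M\in\mathcal L(V)$. Letting $t\to\pm1$ in (1) and using Fatou's lemma gives
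$$\int\frac{d\mu(s)}{1\pm s}\le V\pm\Theta.\tag{7}$$
So $d\mu=(1-s^2)\,d\tilde\mu$, where $\tilde\mu$ is finite and $\int(1\mp s)\,d\tilde\mu\le V\pm\Theta$.

Take a finite symmetric grid in $[-1,1]$ that contains $\pm1$ but not $0$. Split the mass of $\tilde\mu$ at each point between the two neighboring grid points, preserving its mean position, and then multiply by $1-s^2$. The resulting measure $\mu'$ satisfies (7) and tends weakly to $\mu$ as the mesh tends to $0$. It is a finite sum of terms $zz^*\delta_s+\bar zz^T\delta_{-s}$ with $0<s<1$.

Let $u=(1,-i)^T/\sqrt2$, so that $\Theta u=u$ for one mode. For each term, introduce one mode of $E$ with covariance $s^{-1}1$ and real coupling block $s^{-1/2}(zu^*+\bar zu^T)$. The Schur function is then (1) with measure $\mu'$. By (7), $N(\pm1)\ge0$. Since $V_E\pm\Theta_E>0$, the full covariance matrix is physical.

(c) First let $M_0$ and $M_1$ be Schur functions. Mix the two copies of $AB$ on a balanced beam splitter. The first output has covariance $\bar V=(V_0+V_1)/2$. If we discard the second output, the Schur function is $(M_0+M_1)/2$. If we include it in the conditioning system, the Schur function is $2(M_0^{-1}+M_1^{-1})^{-1}$.

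By (a) and (b), both means lie in $\mathcal L(\bar V)$ for all $M_j\in\mathcal L(V_j)$. Iterated arithmetic and harmonic means converge to $M_0\#M_1$, as simultaneous diagonalization by congruence shows. So $M_0\#M_1\in\mathcal L(\bar V)$. Repeated midpoints give all dyadic $\lambda$. ∎

## 3. Arbitrary extensions

### The conditional matrix

Let $\omega$ be a state on $XE$, where $X$ has $n$ modes, zero means and covariance $V$. For bounded operators $x,x'$ and $|t|<1$, define
$$\langle x,x'\rangle_t=\tfrac{1+t}2\operatorname{Tr}\omega x^*x'+\tfrac{1-t}2\operatorname{Tr}\omega x'x^*=:\langle x,x'\rangle_0+t\,[\![x,x']\!].$$
Let $\mathcal H(\omega)$ be the Hilbert space obtained from $\langle\cdot,\cdot\rangle_0$ by removing null vectors and completing. In an eigenbasis of $\omega$, with eigenvalues $p_k$, it is the space of arrays $(x_{kl})$ that are square summable with weight $(p_k+p_l)/2$. We have $[\![x,x']\!]=\langle x,Dx'\rangle_0$, where the self-adjoint contraction $D$ multiplies $x_{kl}$ by
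$$d_{kl}=\frac{p_l-p_k}{p_l+p_k}.$$
The space of a subsystem embeds in $\mathcal H(\omega)$, preserving both forms. If $x$ and $x'$ belong to disjoint subsystems, then $[\![x,x']\!]=0$.

The quadratures of $X$ lie in $\mathcal H(\omega)$, as limits of their truncations. Regard $R$ as the map $z\mapsto\sum_jz_jR_j$ from $\mathbb C^{2n}$ to $\mathcal H(\omega)$. Then $R^*R=V$ and $R^*DR=\Theta$. Define the *conditional matrix* $M(t)$ of $X$ given $E$ by
$$z^*M(t)z=\min\{\langle x,x\rangle_t:\ x\in\mathcal H(\omega),\ R^*Dx=\Theta z\}.\tag{8}$$

Put $\xi_t=(1+tD)^{-1}DR\Theta$, so that
$$\langle\xi_tw,x\rangle_t=[\![R\Theta w,x]\!],\qquad \langle\xi_tw,Rz\rangle_t=w^*z.\tag{9}$$
The constraint in (8) says that $\langle\xi_tw,x\rangle_t=w^*z$ for all $w$. By orthogonal projection onto the range of the injective map $\xi_t$, the minimizer is $\xi_tM(t)z$, and
$$\langle\xi_tw,\xi_tz\rangle_t=w^*M(t)^{-1}z.\tag{10}$$

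**Lemma 6.** *The conditional matrix belongs to $\mathcal L(V)$. If $X=AB$ and $M^A$ is the conditional matrix of $A$ given $E$, then $M^A(t)\ge M(t)_A$.*

*Proof.* Let $\Pi$ be the orthogonal projection onto $\ker(R^*D)$. The feasible vectors in (8) are $Rz+h$ with $h=\Pi h$, and for such $h$ we have $\langle h,Rz\rangle_t=\langle h,Rz\rangle_0$. Minimizing over $h$ gives
$$M(t)=V+t\Theta-R^*\Pi\,(1+t\,\Pi D\Pi)^{-1}\,\Pi R .$$
The spectral theorem for the compression $\Pi D\Pi$ gives (1). The measure has the required symmetry because $x\mapsto x^*$ is antiunitary, anticommutes with $D$, and sends $Rz$ to $R\bar z$.

Every vector feasible for $M^A$ at $z$ is feasible for $M$ at $(z,0)$, because $AE$ and $B$ are disjoint. This proves the second claim. ∎

### Mixing with a Gaussian extension

Let $\rho_{XE}$ have zero means and covariance $V$ on $X$, conditional matrix $M$, and $S(E)<\infty$. Let $\gamma_{X'E'}$ be a Gaussian extension of $\gamma_V$ with Schur function $N$. In the state $\sigma=\rho\otimes\gamma$, apply a beam splitter with outputs
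$$R_\theta=\cos\theta\,R+\sin\theta\,R',\qquad Q=-\sin\theta\,R+\cos\theta\,R'.$$
Both outputs have covariance $V$. Let $\omega_\theta$ be the joint state of the first output and $EE'$. Let $M_\theta$ be its conditional matrix given $EE'$.

**Lemma 7.** *We have*
$$M_\theta\ge\cos^2\theta\,M+\sin^2\theta\,N.\tag{11}$$
*The function $\theta\mapsto S(\omega_\theta)$ is Lipschitz on $[0,\pi/2]$ with constant $\operatorname{Tr}V$. For almost every $\theta$,*
$$\frac{d}{d\theta}S(\omega_\theta)=\frac{\tan\theta}2\int_{-1}^1\Big(\operatorname{Tr}N(t)M_\theta(t)^{-1}-2n\Big)dt.\tag{12}$$

*Proof.* **Step 1: Gaussian integration by parts.** Let $\mathcal S\subset\mathcal H(\sigma)$ be the span of the quadratures of $X'E'$. In its normal modes, $\gamma$ is a product of thermal or vacuum states. In a product eigenbasis of $\sigma$, the number $d_{kl}$ is constant on the support of each creation or annihilation operator of these modes. Hence $\mathcal S$ is invariant under the operator $D$ of $\sigma$.

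Apply (8) to $X'$ in the state $\sigma$. By invariance, the minimizer lies in $\mathcal S$. The feasible elements of $\mathcal S$ are $R'z+h$, with $h$ linear in the quadratures of $E'$. So the minimum is the Schur complement $z^*N(t)z$. By (9), the minimizing $h$ satisfies
$$\langle R'z+h,x\rangle_t=[\![R'\Theta N(t)z,x]\!]\qquad\text{for all }x\in\mathcal H(\sigma).\tag{13}$$

The subspace $\mathcal H(\rho)$ is also $D$-invariant, and it is orthogonal to $\mathcal S$. By (10), the conditional matrix of $XX'$ given $EE'$ is therefore $M\oplus N$. Rotate the quadratures and apply Lemma 6 to obtain (11).

**Step 2: differentiating the entropy.** Let $\Psi=\Psi_\theta$ be a purification of $\sigma$, evolved by the beam splitter. The generator is $\frac12\sum_jP_jQ_j$, where $P_j=\sum_k\Omega_{jk}R_{\theta,k}$. For bounded $x$ on the first output and $EE'$,
$$\frac d{d\theta}\operatorname{Tr}\omega_\theta x=\frac i2\sum_j\big(\langle P_j\Psi,xQ_j\Psi\rangle-\langle Q_j\Psi,xP_j\Psi\rangle\big).\tag{14}$$
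This is immediate when the total photon number of $XX'$ is bounded. That number is conserved, so truncation extends the integrated form of (14) to all finite-energy vectors. The vectors $P_j\Psi$ and $Q_j\Psi$ are continuous in $\theta$. Thus $\omega_\theta$ is continuously differentiable in trace norm.

Take a Schmidt decomposition $\Psi=\sum_k\sqrt{p_k}\,e_k\otimes f_k$, where the $e_k$ are eigenvectors of $\omega_\theta$. Put $P^j_{kl}=\langle e_k,P_je_l\rangle$ and $Q^j_{kl}=\langle f_k,Q_jf_l\rangle$. Let $\eta_\epsilon(p)=-(p+\epsilon)\log(p+\epsilon)+\epsilon\log\epsilon$. The chain rule and (14) give
$$\frac d{d\theta}\operatorname{Tr}\eta_\epsilon(\omega_\theta)=\frac12\sum_{j,k,l}\sqrt{p_kp_l}\,\log\frac{p_l+\epsilon}{p_k+\epsilon}\;(-iP^j_{kl})\,Q^j_{kl}.\tag{15}$$
We have
$$\sqrt{p_kp_l}\,\Big|\log\frac{p_l+\epsilon}{p_k+\epsilon}\Big|\le\sqrt{p_kp_l}\,\Big|\log\frac{p_l}{p_k}\Big|\le p_k+p_l .$$
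By Cauchy–Schwarz, (15) is therefore dominated, independently of $\epsilon$, by a series whose sum is at most $\sum_j\|P_j\Psi\|\,\|Q_j\Psi\|\le\operatorname{Tr}V$.

As $\epsilon\downarrow0$, $\operatorname{Tr}\eta_\epsilon(\omega_\theta)$ increases to $S(\omega_\theta)$, which is finite. Integrate (15) in $\theta$ and use dominated convergence. This proves the Lipschitz bound, and shows that $dS/d\theta$ is given almost everywhere by (15) with $\epsilon=0$.

**Step 3: decomposing the logarithm.** Let $\xi_t$ be the map in (9) for $\omega_\theta$, and let $\varepsilon_j$ be the standard basis of $\mathbb C^{2n}$. We use three identities:
$$\log\frac{p_l}{p_k}=\int_{-1}^1\frac{d_{kl}\,dt}{1+td_{kl}},\qquad -iP_j=R_\theta\Theta\varepsilon_j,\qquad \langle Q_j,x\rangle_t=\sum_{k,l}\sqrt{p_kp_l}\,x_{kl}Q^j_{kl}.$$
The last holds for bounded $x$, and by continuity for all $x\in\mathcal H(\omega_\theta)\subset\mathcal H(\sigma)$. The first integrand has constant sign, so the bound in Step 2 justifies Fubini's theorem. We obtain
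$$\frac{dS}{d\theta}=\frac12\int_{-1}^1\sum_j\langle Q_j,\xi_t\varepsilon_j\rangle_t\,dt.\tag{16}$$

In (13), take $x=\xi_tz$. By (9), $\langle h,\xi_tz\rangle_t=0$, since $E'$ is disjoint from the first output. Also $R'=\sin\theta\,R_\theta+\cos\theta\,Q$, and $[\![Q_j,x]\!]=0$. Hence (9) and (10) give
$$\langle R'z,\xi_tz\rangle_t=\sin\theta\,[\![R_\theta\Theta N(t)z,\xi_tz]\!]=\sin\theta\;z^*N(t)M_\theta(t)^{-1}z .$$
Finally, $Q=(R'-\sin\theta\,R_\theta)/\cos\theta$ and $\langle R_\theta z,\xi_tz\rangle_t=z^*z$. Substituting into (16) proves (12). ∎

## 4. Proofs of Theorem 1 and Corollary 4

By (5) and Lemma 5, the infimum of $I(A:B|E)$ over Gaussian extensions of $\gamma_V$ is $F_*=\min_{\mathcal L(V)}F$. It remains to show that every extension of $\rho_{AB}$ has $I(A:B|E)\ge F_*$.

Local displacements make the means zero. We may also assume that $E$ is finite dimensional. To see this, apply to $E$ channels with finite-dimensional output that converge strongly to the identity. Both $I(A:BE)$ and $I(A:E)$ converge, by monotonicity and lower semicontinuity of relative entropy.

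**One step.** Fix $0<\delta\le\pi/4$ and put $\ell=-\log\cos\delta=\int_0^\delta\tan\theta\,d\theta<1$. Consider any state on $ABE$ with zero means and covariance $V$ on $AB$, and with $S(E)<\infty$. Let $M$ be its conditional matrix. Mix it with a Gaussian extension having Schur function $N$, and let $I(\theta)=I(A:B|EE')_{\omega_\theta}$.

Apply (12) to $A$, $B$ and $AB$:
$$I'(\theta)=\frac{\tan\theta}2\int_{-1}^1\Big[\sum_{X=A,B}\big(\operatorname{Tr}N_X(M^X_\theta)^{-1}-2n_X\big)+\big(2n-\operatorname{Tr}NM_\theta^{-1}\big)\Big]dt .$$
Since $1-x\le-\log x$, the last parenthesis is at most $\log\det M_\theta-\log\det N$.

By Lemma 6 and (11),
$$\operatorname{Tr}N_X(M_\theta^X)^{-1}\le\operatorname{Tr}N_X(\cos^2\theta\,M_X+\sin^2\theta\,N_X)^{-1}.$$
Lemmas 5 and 6 allow us to let $N\to M$. The right side then tends to $2n_X$ pointwise. It is bounded by a constant times
$$\min\{\sin^{-2}\theta,\ (1-|t|)^{-1}\}\le\frac1{\sin\theta\,\sqrt{1-|t|}},$$
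which is integrable against $\tan\theta\,d\theta\,dt$ on $(0,\delta)\times(-1,1)$. Moreover $L(N)\to L(M)$. By (11) and concavity of $\log\det$, we also have $L(M_\theta)\ge\min\{L(M),L(N)\}$.

Consequently, for each $\eta>0$ we can choose $N$ so that, for all $0<\theta\le\delta$,
$$I(\theta)\le I(0)+\tfrac12\ell\Delta+\eta,\qquad L(M_\theta)\ge L(M)-\eta,\tag{17}$$
where $\Delta=\sup_{0<\theta\le\delta}\big(L(M_\theta)-L(M)\big)_+$.

**Iteration.** Fix $\epsilon,T>0$. Repeat this construction, each time absorbing $E'$ into $E$. At step $j\ge1$, use $\eta_j=\ell2^{-j}$ and choose the angle as follows.

- If $\Delta\le\epsilon$, take a *full step*, with $\theta=\delta$.
- Otherwise take a *short step*, with any $\theta\le\delta$ such that $L(M_\theta)-L(M)\ge\Delta/2$.

The functional $L$ has finite oscillation $L_0$ on $\mathcal L(V)$. Its decreases along the iteration sum to at most $\ell$, and each short step increases it by at least $\epsilon/2$. So there are only finitely many short steps. Stop after $\lceil T/\ell\rceil$ full steps.

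By (17), the quantity $I-\ell L$ increases by at most $\eta_j$ in a short step, and by at most $\ell\epsilon/2+2\eta_j$ in a full step. Therefore
$$I_{\rm final}\le I_{\rm initial}+\ell(L_0+2)+\tfrac12\epsilon(T+\ell).\tag{18}$$

The final quadratures are $\cos\vartheta\,R+\sin\vartheta\,R''$, where $\cos\vartheta=\prod_j\cos\theta_j\le e^{-T}$. Here $R''$ is a normalized linear combination of the Gaussian quadratures that were mixed in. Together with all the systems $E'$, it forms a Gaussian extension of $\gamma_V$ that is independent of the original state.

The final state is thus a single mixture, at angle $\vartheta$, of the original state with a Gaussian extension. At angle $\pi/2$, the same mixture has conditional mutual information at least $F_*$, by (5). The Lipschitz bound of Lemma 7, applied to $A$, $B$ and $AB$, gives
$$F_*\le I_{\rm final}+2\operatorname{Tr}V\,\arcsin(e^{-T}).$$
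Combine this with (18), let $\delta,\epsilon\to0$, and then let $T\to\infty$. This proves Theorem 1. ∎

**Remark.** Suppose $V\ge1$ is not block diagonal. Then $1+t\Theta\in\mathcal L(V)$, so $E_{\rm sq}(\gamma_V)=0$. The off-diagonal block of a Schur function is rational in $t$ and tends to that of $V$ at infinity, so it cannot vanish identically. Thus no finite-mode Gaussian extension attains the infimum.

*Proof of Corollary 4.* Fix a Gaussian isometric dilation $A'\to BC$ of the channel. Given a finite-energy input, consider the Gaussian input with the same first and second moments, and a Gaussian purification of it on $AA'$.

Gaussian purifications of a state agree up to vacuum modes and a Gaussian unitary on the purifying system. Hence every Gaussian extension of the Gaussian output on $AB$ comes from a Gaussian isometry $C\to EE'$. Apply the same isometry with the original input.

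By purity, $I(A:B|E)=S(B|E)+S(B|E')$. At fixed covariance, conditional entropy is maximized by the Gaussian state [21]. Theorem 1 now shows that the Gaussian input, which has the same energy, gives at least as much squashed entanglement. Gaussian extensions suffice for that input. ∎

## 5. Two modes and the proof of Theorem 3

Let $Z=\operatorname{diag}(1,-1)$. To a real symmetric $2\times2$ matrix $v$ with $v\pm Z\ge0$, associate the Gaussian state $\gamma[v]$ with covariance
$$V=\begin{pmatrix}v_{11}1&v_{12}Z\\v_{12}Z&v_{22}1\end{pmatrix}.$$
Let $\mathcal M(v)$ be the set of nonnegative $2\times2$ functions
$$m(t)=v+tZ-\int\frac{d\mu(s)}{1+st},$$
where $\mu\ge0$ is finite and no symmetry is imposed.

Recall $u=(1,-i)^T/\sqrt2$. In the basis $(u,0),(0,\bar u),(\bar u,0),(0,u)$, we have $V=v\oplus v$ and $\Theta=Z\oplus(-Z)$. The elements of $\mathcal L(V)$ that are block diagonal in this basis are exactly $m(t)\oplus\overline{m(-t)}$ with $m\in\mathcal M(v)$. In particular, Lemma 5(a), Lemma 5(c) and (7) apply to $\mathcal M(v)$.

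The local rotation $O=\Omega\oplus(-\Omega)$ acts as $(-i)\oplus i$ on these two blocks. For $M\in\mathcal L(V)$, the function $M\#(OMO^T)$ lies in $\mathcal L(V)$ and commutes with $O$, so it is block diagonal. By (6), its value of $F$ is at most $F(M)$. Theorem 1 therefore gives
$$E_{\rm sq}(\gamma[v])=\min_{m\in\mathcal M(v)}\frac14\int_{-1}^1\Phi(m(t))\,dt,\qquad \Phi(m)=\log\frac{m_{11}m_{22}}{\det m}.\tag{19}$$

*Proof of Theorem 3.* Put $k=\bar n+1$. The state is $\gamma[v]$ with
$$v=U\operatorname{diag}(2k-1,1)\,U,\qquad U=\begin{pmatrix}\sqrt\kappa&\sqrt{\kappa-1}\\ \sqrt{\kappa-1}&\sqrt\kappa\end{pmatrix},\qquad UZU=Z.$$
For $m\in\mathcal M(v)$, consider $U^{-1}mU^{-1}$. Its second diagonal entry stays nonnegative as $t\to1$, which forces its measure to be supported in the first diagonal entry. Hence
$$m=U\operatorname{diag}(h,1-t)\,U,\qquad h=2k-1+t-G>0,\qquad G(t)=\int\frac{d\mu(s)}{1+st},$$
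for a scalar measure $\mu\ge0$. With $q=(h-1+t)/(h+1-t)\in(-1,1)$, we find
$$\Phi(m)=\log\frac{(2\kappa-1)^2-q^2}{1-q^2}.\tag{20}$$
Its power series shows that this function of $q$ is even and convex.

We claim that $q(t)-q(-t)\ge2t/k$ for $0<t<1$. On $L^2(\mu)$, let $Y$ be multiplication by $s$, let $j$ be the constant function $1$, and let $K=1-|j\rangle\langle j|/(2k)$. Since $G(t)<2k$, the operator $K+tY$ is positive and invertible for $|t|<1$. In particular $K+Y\ge0$. The rank-one resolvent formula gives
$$q(t)=1-\frac{2(1-t)}{2k-G(t)}=1-\frac{1-t}k-\frac{1-t}{2k^2}\langle j,(K+tY)^{-1}j\rangle .$$
Now $(1+t)(K+tY)-(1-t)(K-tY)=2t(K+Y)\ge0$. Taking inverses gives $(1+t)(K-tY)^{-1}\ge(1-t)(K+tY)^{-1}$, which proves the claim.

By evenness and convexity, the average of (20) at $t$ and $-t$ is at least its value at $q=t/k$. The function $q=t/k$ is attained by $\mu=2\bar n\,\delta_{-1/k}$. Thus
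$$E_{\rm sq}=\frac14\int_{-1}^1\log\frac{(2\kappa-1)^2k^2-t^2}{k^2-t^2}\,dt,$$
and (4) gives the stated value. ∎

## 6. Proof of Theorem 2

Put $f=(1,-\sqrt\tau)^T$. We first reduce the channel problem to minimizing (19) under the constraint $f^Tvf\le y$. We then exhibit the optimizer.

### 6.1. Teleportation

**Lemma 8.** *If $f^Tvf\le y$, then $E_{\rm sq}(\mathcal N_{\tau,y})\le E_{\rm sq}(\gamma[v])$.*

*Proof.* Give the first mode $B_0$ of $\gamma[v]$ to the receiver and the second mode $A_0$ to the sender. As in [10], the sender measures the commuting pair $\Xi=R_{A'}-ZR_{A_0}$, and the receiver displaces $B_0$ by $\sqrt\tau\,\Xi$. The output is
$$R_B=\sqrt\tau\,R_{A'}+(R_{B_0}-\sqrt\tau\,ZR_{A_0}).$$
This implements $\mathcal N_{\tau,f^Tvf}$. Further local noise cannot increase $E_{\rm sq}$, so it suffices to treat this channel.

The rest is the usual monotonicity argument, adapted to a continuous outcome. Fix an input $\psi_{AA'}$ and a Gaussian extension of $\gamma[v]$, and put $I_0=I(A_0:B_0|E)$. Let $\Xi_k$ be successively finer finite-valued roundings that converge pointwise to $\Xi$. Let $B_k$ be the output obtained by using $\Xi_k$ for the displacement. The chain rule and data processing give
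$$I(A:B_k|E\Xi_k)=I(A:B_0|E\Xi_k)\le I(A\Xi_k:B_0|E)\le I(AA'A_0:B_0|E)=I_0 .$$

The numbers $I(A:E\Xi_k)$ increase to a limit $I_\infty\le2S(A)$. For $j\le k$, we therefore have $I(A:B_kE\Xi_j)\le I_0+I_\infty$. Let $k\to\infty$. The states converge in trace norm, so lower semicontinuity gives $I(A:BE\Xi_j)\le I_0+I_\infty$. Hence $\limsup_jI(A:B|E\Xi_j)\le I_0$. Take the infimum over Gaussian extensions and use Theorem 1. ∎

### 6.2. The optimizer

The left side of (2) has derivative $1-r^2/(\sin^2\varphi+r^2\cos^2\varphi)>0$ and runs from $|r|\pi/2$ to $\pi/2$. So $\varphi$ exists, is unique, and depends continuously on $y$. Set
$$\chi=\arctan(r\cot\varphi),\qquad\alpha=\varphi+\chi,\qquad\beta=\varphi-\chi,\qquad(a,b,c)=\tfrac2\pi(\alpha,\beta,\chi).$$
Then $a,b,c\in(-1,1)$, and
$$\cos\alpha=\tau\cos\beta,\qquad a+\tau b=y,\qquad 2c=a-b .$$
Define
$$k_1=\frac{\cos\chi}{\sin\varphi},\qquad k_2=\frac{\sqrt\tau\cos\beta}{\sin\varphi}=\frac{\cos\alpha}{\sqrt\tau\sin\varphi}.$$
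The right side of (3) is $\log k_1$. The addition formulas give $k_1^2-k_2^2=1$ and
$$k_1e^{-i\alpha}-\sqrt\tau\,k_2e^{-i\chi}=-i,\qquad k_2e^{-i\chi}-\sqrt\tau\,k_1e^{i\beta}=-i\sqrt\tau.\tag{21}$$

For $|x|<1$, put
$$p_x(t)=(1+t)^{\frac{1+x}2}(1-t)^{\frac{1-x}2},\qquad d\pi_x(s)=\frac{\cos(\pi x/2)}{\pi}\,\frac{ds}{p_x(s)} .$$
By Euler's beta integral, $\pi_x$ is a probability measure on $(-1,1)$ with mean $-x$, and
$$\int\frac{d\pi_x(s)}{1+st}=\frac1{p_{-x}(t)}=\frac{p_x(t)}{1-t^2}.\tag{22}$$

Our optimizer is
$$m_*(t)=\begin{pmatrix}k_1p_a(t)&k_2p_c(t)\\k_2p_c(t)&k_1p_{-b}(t)\end{pmatrix}.$$
Since $p_ap_{-b}=p_c^2$, we have $\Phi(m_*(t))=2\log k_1$ for every $t$. Thus $\frac14\int\Phi(m_*)\,dt=\log k_1$.

**Lemma 9.** *There are $v_\epsilon$ and $m_\epsilon\in\mathcal M(v_\epsilon)$ such that, as $\epsilon\to0$, $m_\epsilon\to m_*$ uniformly, $f^Tv_\epsilon f\to y$, and $\frac14\int\Phi(m_\epsilon)\,dt\to\log k_1$.*

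*Proof.* By (22),
$$m_*(t)=\int\frac{1-t^2}{1+st}\,d\nu(s),\qquad \nu=\begin{pmatrix}k_1\pi_a&k_2\pi_c\\k_2\pi_c&k_1\pi_{-b}\end{pmatrix}.\tag{23}$$
The density of $\nu$ is $\pi^{-1}k_1\cos\beta\;ww^T$, where $w=(\sqrt\tau\,p_a^{-1/2},\,p_{-b}^{-1/2})^T$. So $\nu\ge0$. The vector $e=w(0)=(\sqrt\tau,1)^T$ is orthogonal to $f$, so the density of $f^T\nu f$ is $O(s^2)$ near $0$.

We need two moments of $\nu$. Analytic continuation of (22) gives
$$\int\frac{d\pi_x(s)}{s+\zeta}=\frac{-ie^{-i\pi x/2}}{p_{-x}(\zeta)}=-ie^{-i\pi x/2}\big(1+x\zeta+O(\zeta^2)\big),\qquad\operatorname{Im}\zeta>0 .$$
Let $W(\zeta)=\int(s+\zeta)^{-1}d\nu(s)$, and let $\zeta\to0$ along the imaginary axis. From (21), we get $W(i0)f=-Zf$ and $f^TW'(i0)f=-(a+\tau b)$.

The real part of $W(i0)$ is the principal value of $\int s^{-1}d\nu$. A real symmetric matrix that annihilates $f$ is a multiple of $ee^T$. The density is smooth near $0$, so for some real $\varsigma$,
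$$-\int_{|s|>\epsilon}\frac{d\nu}s=Z+\varsigma\,ee^T+O(\epsilon),\qquad \int\frac{f^Td\nu\,f}{s^2}=y.\tag{24}$$

Restrict $\nu$ to $|s|>\epsilon$ and correct the first moment in (24) as follows. If $H=H_+-H_-$ is real symmetric, adding the measure
$$\sqrt\epsilon\,\big(H_+\delta_{\sqrt\epsilon}+H_-\delta_{-\sqrt\epsilon}\big)$$
subtracts $H$ from $-\int s^{-1}d\nu$ and adds $|H|/\sqrt\epsilon$ to $\int s^{-2}d\nu$. Do this separately for $H=\varsigma ee^T$ and for the $O(\epsilon)$ term. We obtain positive measures $\nu_\epsilon$, supported away from $0$, that converge to $\nu$ in total variation. They satisfy $-\int s^{-1}d\nu_\epsilon=Z$. The matrices $v_\epsilon=\int s^{-2}d\nu_\epsilon$ satisfy $f^Tv_\epsilon f\to y$.

Define $m_\epsilon\ge0$ by (23) with $\nu_\epsilon$ in place of $\nu$. The identity
$$\frac{1-t^2}{1+st}=\frac1{s^2}-\frac ts-\frac{1-s^2}{s^2}\,\frac1{1+st}$$
shows that $v_\epsilon\pm Z\ge0$ and $m_\epsilon\in\mathcal M(v_\epsilon)$. The kernel in (23) lies between $1-|t|$ and $2$. This gives uniform convergence of $m_\epsilon$ and dominated convergence of $\int\Phi(m_\epsilon)\,dt$. ∎

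**Upper bound.** Apply Lemma 9 with some $y'\in(|1-\tau|,y)$ in place of $y$. For small $\epsilon$ we have $f^Tv_\epsilon f\le y$. Use Lemma 8 and (19), let $\epsilon\to0$, and then let $y'\uparrow y$. This gives $E_{\rm sq}(\mathcal N_{\tau,y})\le\log k_1$.

### 6.3. The lower bound

For a bounded Hermitian $2\times2$ function $m$, define the linear functional
$$\Lambda(m)=\int m_{11}\,d\pi_a+\tau\int m_{22}\,d\pi_{-b}-2\sqrt\tau\,\operatorname{Re}\int m_{12}\,d\pi_c .$$
Let $m\in\mathcal M(v)$ have measure $\mu$, and put $\tilde f=(p_{-a}^{-1/2},\,-\sqrt\tau\,p_b^{-1/2})^T$. By (22),
$$\Lambda(m)=f^Tvf-(a+\tau b)-\int\tilde f(s)^Td\mu(s)\tilde f(s)\ \le\ f^Tvf-y.\tag{25}$$
All integrals converge, by (7) and the bound $p_x(s)\ge(1-s^2)/2$.

The derivative of $\Phi$ at $m_*(t)$ in the direction $h$ is
$$d\Phi_{m_*}[h]=-\frac{k_2^2}{k_1}\Big(\frac{h_{11}}{p_a}+\frac{h_{22}}{p_{-b}}\Big)+2k_2\frac{\operatorname{Re}h_{12}}{p_c}.$$
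Comparing coefficients gives
$$\int_{-1}^1d\Phi_{m_*(t)}[h(t)]\,dt=-k_3\Lambda(h),\qquad k_3=\frac{\pi k_2}{\sqrt\tau\cos\chi}>0.\tag{26}$$
Since $\Phi$ is invariant under scalar multiplication, $\Lambda(m_*)=0$.

Let $m_\lambda=m_*\#_\lambda m$, with $\lambda$ dyadic. By Lemma 5(c), inequality (25) applies to $m_\epsilon\#_\lambda m$, with the matrix $(1-\lambda)v_\epsilon+\lambda v$. Letting $\epsilon\to0$ and using bounded convergence gives $\Lambda(m_\lambda)\le\lambda(f^Tvf-y)$. By (26),
$$\int_{-1}^1d\Phi_{m_*}\Big[\frac{m_\lambda-m_*}\lambda\Big]dt\ \ge\ -k_3(f^Tvf-y).\tag{27}$$

We now let $\lambda\to0$. Write $m_\lambda=m_*^{1/2}e^{\lambda H}m_*^{1/2}$. Both $m$ and $m_*$ are bounded above by a constant and below by a positive multiple of $1-|t|$. Hence $e^{\|H(t)\|}\le C/(1-|t|)$. Also $|d\Phi_{m_*}[h]|\le4\|m_*^{-1/2}hm_*^{-1/2}\|$. For $\lambda\le\frac12$, the integrand in (27) is therefore dominated by the integrable function $4\|H\|e^{\|H\|/2}$.

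Its pointwise limit is $\frac d{d\lambda}\Phi(m_\lambda)\big|_{\lambda=0}$, which by (6) is at most $\Phi(m)-\Phi(m_*)$. Together with (19), this proves that for every $v$,
$$E_{\rm sq}(\gamma[v])\ \ge\ \log k_1-\frac{k_3}4\,(f^Tvf-y).\tag{28}$$

Finally, send half of a two-mode squeezed vacuum with marginal covariance $x1$ through $\mathcal N_{\tau,y}$. The output is $\gamma[v]$, where
$$v=\begin{pmatrix}\tau x+y&\sqrt{\tau(x^2-1)}\\ \sqrt{\tau(x^2-1)}&x\end{pmatrix},\qquad f^Tvf=y+2\tau\big(x-\sqrt{x^2-1}\big).$$
Letting $x\to\infty$ in (28) gives $E_{\rm sq}(\mathcal N_{\tau,y})\ge\log k_1$. This completes the proof of Theorem 2. ∎
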